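# A counterexample to the Bahlekeh–Dembegioti–Talelli conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bahlekeh, Dembegioti and Talelli conjectured that a group has finite Gorenstein cohomological dimension if and only if it has a finite-dimensional classifying space for proper actions. We construct a two-generator group of Gorenstein cohomological dimension 2 that does not act with finite stabilisers on any finite-dimensional contractible complex. The group is residually finite and amenable, and has asymptotic dimension 1 and rational homological dimension 1. We also give a finitely presented counterexample.

## 1. Introduction

The Gorenstein cohomological dimension $\operatorname{Gcd}_RG$ of a group $G$ is the Gorenstein projective dimension of the trivial $RG$-module $R$. Stergiopoulou [St] introduced its projectively coresolved Gorenstein flat analogue $\widetilde{\operatorname{Gcd}}_RG\ge\operatorname{Gcd}_RG$, and showed that the two agree over $\mathbb Z$.

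Over $\mathbb Z$, their finiteness is equivalent to the finiteness of the Gedrich–Gruenberg invariant $\operatorname{spli}\mathbb ZG$. It is also equivalent to the existence of a *characteristic module* [BDT, ET, St]. Over $R$, this means an $R$-projective $RG$-module of finite projective dimension containing the trivial module as an $R$-split submodule.

The central conjecture about these invariants says that they have a geometric meaning.

**Conjecture** (Bahlekeh–Dembegioti–Talelli [BDT]; in terms of spli, Talelli [Ta]). $\operatorname{Gcd}_{\mathbb Z}G<\infty$ if and only if $G$ has a finite-dimensional classifying space for proper actions $\underline EG$.

The "if" direction is known. The converse was known when $\operatorname{Gcd}_{\mathbb Z}G\le1$, in which case $G$ acts on a tree with finite stabilisers [BDT]. By Kropholler–Mislin [KM], it also holds for $\mathbf H\mathfrak F$-groups with a bound on the orders of finite subgroups; see also [Lü]. In the other direction, Leary–Nucinkis [LN] and Leary–Petrosyan [LP] showed that the two dimensions can differ by arbitrarily large finite amounts.

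We show that the conjecture fails in the first open dimension.

**Theorem A.** *There is a two-generator group $G$ with the following properties.*

1. *$\operatorname{Gcd}_{\mathbb Z}G=2$, and $\widetilde{\operatorname{Gcd}}_RG\le 2$ for every commutative ring $R$. Also $\operatorname{silp}\mathbb ZG=\operatorname{spli}\mathbb ZG\le3$.*
2. *For every prime $p$, there is no finite-dimensional $\mathbb F_p$-acyclic $G$-CW complex with finite stabilisers. In particular there is no finite-dimensional $\underline EG$.*
3. *$G$ is residually finite and amenable, $\operatorname{asdim}G=1$, $\operatorname{hd}_{\mathbb Q}G=1$ and $\operatorname{cd}_{\mathbb Q}G=2$.*

*In fact every non-elementary, virtually compact special hyperbolic group has a quotient satisfying (1)–(3).*

**Theorem B.** *There is a finitely presented group with $\operatorname{Gcd}_{\mathbb Z}\le4$ that satisfies (2).*

**Corollary C.** *The group $G$ of Theorem A*

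1. *has infinite $\mathfrak F$-cohomological dimension in the sense of Nucinkis [Nu];*
2. *is not a filtered colimit of groups of rational cohomological dimension at most 1;*
3. *is not elementary amenable.*

Part (2) disproves, over $\mathbb Q$, the conjecture of Bridson and Kropholler that groups of homological dimension one are such colimits [BK, Conjecture II.1]. Part (3) answers negatively the question, raised in [De], whether amenable groups of finite cohomological dimension over a field are elementary amenable.

Our groups have torsion. We do not decide whether a torsion-free group of finite Gorenstein cohomological dimension has finite cohomological dimension.

**Method.** We construct $G$ as a limit of hyperbolic groups. At each stage we colour the group periodically with two colours, and use the iterated Dehn filling of Agol, Groves and Manning to make the monochromatic components finite. In the limit, these colourings give a characteristic module.

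Filling creates torsion, and the main problem is to control it. Theorem 5.1 does the filling so that torsion elements acquire no new images in a prescribed finite quotient. This preserves high-dimensional mod $p$ classes that obstruct proper actions. The new ingredient is a random colouring of a cube complex whose components are quasiconvex and whose component stabilisers have no roots in the forbidden cosets.

## 2. Conventions and quoted results

Let $\mathcal V$ be the class of hyperbolic groups with a finite-index subgroup that is the fundamental group of a compact special cube complex. Hyperplanes of special complexes are embedded and two-sided. We write $\widehat G$ for the profinite completion, and a bar denotes closure in it. Homomorphisms to $\mathbb Z^I$ are extended continuously to homomorphisms $\widehat G\to\widehat{\mathbb Z}^I$ without change of notation. Recall that $\widehat{\mathbb Z}$ is torsion-free.

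We use the following results about groups $G\in\mathcal V$.

**(V1)** [HW, Mi] $G$ is residually finite. Quasiconvex subgroups and their double cosets are separable. Each quasiconvex subgroup has a finite-index subgroup that is a retract of a finite-index subgroup of $G$. A compact special cube complex has a local isometry to a finite Salvetti complex, which makes its fundamental group a virtual retract of the right-angled Artin group.

**(V2)** [WZ, Proposition 3.2] $G$ is good in Serre's sense. In particular, every class in $H^*(G;\mathbb F_p)$ is inflated from a finite quotient.

**(V3)** [BZ, Corollary D] Every element of finite order in $\widehat G$ is conjugate to an element of $G$.

**(V4)** [WZ, Lemma 1.7 and Theorem 3.3] Suppose $G$ is the fundamental group of a compact special cube complex. Every quasiconvex subgroup is malnormal in some finite-index subgroup containing it. The closures of a finite malnormal family of quasiconvex subgroups form a malnormal family in $\widehat G$.

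Let $\mathcal H$ be a finite set of quasiconvex subgroups of $G$. Its *height* is the largest number of distinct cosets $aH$, with $H\in\mathcal H$, whose stabilisers $aHa^{-1}$ have infinite intersection. The height is finite [GMRS], and it is zero exactly when all members of $\mathcal H$ are finite.

Consider the minimal infinite intersections $D$ of conjugates of members of $\mathcal H$. Each has finite index in its commensurator $P$. Let $\mathcal P(\mathcal H)$ be a set of conjugacy representatives of these commensurators. It is a finite almost malnormal collection of quasiconvex subgroups [AGM1; GM2, §6].

**(V5) Dehn filling.** Let $\mathcal P$ be a finite almost malnormal collection of infinite quasiconvex subgroups of $G$. There are finite-index subgroups $\dot P\trianglelefteq P$, for $P\in\mathcal P$, with the following property. Suppose $K_P\trianglelefteq P$, $K_P\le\dot P$ and $P/K_P\in\mathcal V$, and put $G'=G/\langle\!\langle K_P:P\in\mathcal P\rangle\!\rangle$. Then:

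* **(a)** $G'\in\mathcal V$, and each $P/K_P$ embeds in $G'$ as a quasiconvex subgroup.
* **(b)** Each torsion element of $G'$ is the image of a torsion element of $G$, or of an element conjugate into some $P$.
* **(c)** If $\mathcal P=\mathcal P(\mathcal H)\neq\emptyset$ and all $P/K_P$ are finite, then the image of $\mathcal H$ consists of quasiconvex subgroups and has strictly smaller height.

Part (a) is Wise's malnormal special quotient theorem [Wi], in the form [AGM2, Theorem 2.7], together with [Os]. For (b) see [GM1, §4] or [DG, Lemma 4.3]. For (c) see [AGM1], [Ag, Appendix] and, for collections of subgroups, [GM2, §6]. The hypotheses "sufficiently long" and "$\mathcal H$-filling" in these sources are absorbed into the choice of $\dot P$, by using residual finiteness and requiring $\dot P\le D$.

Finitely generated groups carry left-invariant word metrics, and quotients carry the image generating set. A *colouring* is a map to $\{0,1\}$. An *$r$-chain* is a finite sequence of points with consecutive distances at most $r$. The *$r$-components* of a colouring are the classes of points joined by monochromatic $r$-chains. A colouring of a group is *periodic* if it is invariant under left multiplication by a finite-index subgroup.

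## 3. An obstruction that survives in quotients

**Lemma 3.1.** *Let $\Lambda\to Q$ be a homomorphism that kills all torsion elements, and suppose $H^k(Q;\mathbb F_p)\to H^k(\Lambda;\mathbb F_p)$ is nonzero. Then $\mathbb F_p$ has no resolution of length less than $k$ by direct summands of permutation $\mathbb F_p\Lambda$-modules with finite stabilisers. In particular, an $\mathbb F_p$-acyclic $\Lambda$-CW complex with finite stabilisers has dimension at least $k$.*

*Proof.* Let $C_*$ be a resolution by such modules, and let $P_*$ be a free $\mathbb F_pQ$-resolution of $\mathbb F_p$. A finite subgroup $F\le\Lambda$ acts trivially on $P_*$. Hence $\operatorname{Hom}_\Lambda(\mathbb F_p[\Lambda/F],-)$ preserves the exactness of $P_*\to\mathbb F_p\to0$, and the identity of $\mathbb F_p$ lifts to a $\Lambda$-chain map $C_*\to P_*$.

A free $\mathbb F_p\Lambda$-resolution maps to $C_*$, and the composite to $P_*$ induces the given map on cohomology. So $C_k\ne0$. ∎

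Let $N\trianglelefteq G$ have finite index. Call an epimorphism $\pi:G\to G'$ **$N$-admissible** if

* $\ker\pi\le N$, and
* every torsion element of $G'$ has the same image in $G/N$ as some torsion element of $G$.

If $\pi$ is $N$-admissible and $\pi'$ is $N'$-admissible with $N'\le\pi(N)$, then $\pi'\pi$ is $N$-admissible.

A **$(k,p)$-witness** in $G$ is a pair $N\le\Lambda$ of finite-index normal subgroups such that all torsion elements of $\Lambda$ lie in $N$ and inflation $H^k(\Lambda/N;\mathbb F_p)\to H^k(\Lambda;\mathbb F_p)$ is nonzero. Lemma 3.1 applies to $\Lambda\to\Lambda/N$.

**Lemma 3.2.** *An $N$-admissible epimorphism $\pi$ sends a $(k,p)$-witness $N\le\Lambda$ to a $(k,p)$-witness.*

*Proof.* A torsion element of $\pi(\Lambda)$ has the same image in $G/N$ as a torsion element $t\in G$. Then $t\in\Lambda$, so $t\in N$. Inflation to $\Lambda$ factors through $H^k(\pi(\Lambda);\mathbb F_p)$, so inflation to $\pi(\Lambda)$ is nonzero. ∎

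**Proposition 3.3.** *Let $G\in\mathcal V$ be non-elementary, let $N\trianglelefteq G$ have finite index, and let $k\ge2$. There is an $N$-admissible quotient $G'\in\mathcal V$ containing a pair $N'\le\Lambda$ that is a $(k,p)$-witness for all primes $p\le k$. One may take $N'$ inside any prescribed finite-index subgroup of $G'$.*

*Proof.* Choose a closed orientable hyperbolic $k$-manifold with fundamental group $B\in\mathcal V$. Standard arithmetic manifolds provide one [BW, Ag]. Suppose $B$ has $b$ generators.

Let $E$ be the maximal finite normal subgroup of $G$. For every $n$, the group $G$ contains an almost malnormal quasiconvex subgroup $F_n\times E$, with $F_n$ free of rank $n$ [DGO, Theorem 6.14]. For large $n$, there are $b+1$ basis elements $x_0,\dots,x_b$ with the same image in $G/N$. The elements $x_ix_0^{-1}$, for $1\le i\le b$, generate a free factor $F$ of $F_n$ contained in $N$. So $P=F\times E$ is almost malnormal and quasiconvex in $G$.

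Choose an epimorphism $F\to B$ and apply (V5) with $K_P=\ker(F\to B)\cap\dot P$. The group $P/K_P$ is commensurable with $B$, so it lies in $\mathcal V$. The filling $G\to G'$ is $N$-admissible by (V5b), since $P$ and $E$ have the same image in $G/N$.

By (V5a) and (V1), a finite-index subgroup of $G'$ retracts onto a finite-index subgroup of $B$. By transfer, $H^k(\Lambda;\mathbb Q)\ne0$ for some torsion-free finite-index normal subgroup $\Lambda$ of $G'$. The homology groups of $\Lambda$ are finitely generated, so $H^k(\Lambda;\mathbb F_p)\neq0$ for every $p$. By (V2), every sufficiently small finite-index $N'\trianglelefteq G'$ has the required property. ∎

## 4. Three lemmas

**Lemma 4.1.** *Let $G\in\mathcal V$, and let $K_1,\dots,K_n$ be quasiconvex subgroups. Suppose some element $u\in\widehat G$ of infinite order is conjugate in $\widehat G$ into every $\overline{K_i}$. Then some element of $G$ of infinite order is conjugate in $G$ into every $K_i$.*

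*Proof.* Suppose not. By (V4), there is a finite-index normal subgroup $\Gamma$, the fundamental group of a compact special cube complex, in which every $K_i\cap\Gamma$ is malnormal. Write the elements conjugating $\overline{K_i}$ to subgroups containing $u$ as $b_ia_i$, with $b_i\in\widehat\Gamma$ and $a_i\in G$. Replace $G$ by $\Gamma$, each $K_i$ by $a_i(K_i\cap\Gamma)a_i^{-1}$, and $u$ by a power, and discard repeated subgroups.

Each $K_i$ is now malnormal. So $n$ distinct cosets with infinite common stabiliser would include one coset of each $K_i$, which we have assumed impossible. Thus $\{K_1,\dots,K_n\}$ has height less than $n$. If $n=1$ this is absurd. If $n=2$ the family is malnormal, contradicting (V4). This proves the lemma for $n\le2$.

It remains to prove the following statement, for all $G\in\mathcal V$:

> If $n$ distinct quasiconvex subgroups form a set $\mathcal K$ of height less than $n$, then no element $u\in\widehat G$ of infinite order is conjugate into all their closures.

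We induct on the height, the case of height zero being clear. Suppose $u$ exists. Let $P\in\mathcal P(\mathcal K)$ be the commensurator of the minimal intersection $D$. By minimality, any conjugate of $K_i$ meeting $P$ in an infinite subgroup contains $D$. Since the height is less than $n$, some $K_i$ has no such conjugate. The case of two subgroups, applied to $P$ and $K_i$, shows that $u$ is not conjugate into $\overline P$.

Let $Z\subseteq\widehat G$ be the union of all conjugates of the groups $\overline P$ and of the torsion elements of $G$. It is compact, because $G$ has finitely many conjugacy classes of torsion elements, and $u\notin Z$. Choose a finite quotient $G/N$ in which the image of $u$ lies outside the image of $Z$ and the $K_i$ have distinct images.

Apply (V5) to $\mathcal P(\mathcal K)$ with $K_P=\dot P\cap N$, obtaining $G'$. By (V5b) and (V3), every torsion element of $\widehat{G'}$ maps into the image of $Z$ in $G/N$. So the image of $u$ in $\widehat{G'}$ has infinite order. By (V5c), this contradicts the induction hypothesis. ∎

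A *wall cocycle* on a cube complex is an integral 1-cochain taking equal values on parallel oriented edges of each square. It defines a homomorphism from the fundamental group to $\mathbb Z$.

**Lemma 4.2.** *Let $M$ be a compact special cube complex, and let $1\ne u\in\widehat{\pi_1M}$. There are a finite cover $M'$, a wall cocycle $\varphi$ on $M'$, and $n\ge1$ such that $u^n\in\widehat{\pi_1M'}$ and $\varphi(u^n)\ne0$.*

*Proof.* A virtual retract embeds on profinite completions, and wall cocycles pull back under local isometries. By (V1), we may therefore assume that $M$ is the Salvetti complex of a right-angled Artin group $A$. We induct on the number of generators.

Fix a generator $s$. Let $A'$ be generated by the other generators, and let $A''\le A'$ be generated by those that commute with $s$. If $u$ survives under the retraction $\widehat A\to\widehat{A'}$, apply the induction hypothesis and pull back along the map collapsing the $s$-edges.

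Otherwise, choose a homomorphism $f$ from $A$ to a finite group with $f(u)\ne1$. It factors through the HNN extension
$$E=\langle f(A'),s\mid [s,f(A'')]=1\rangle .$$
The kernel $F$ of the retraction $E\to f(A')$ killing $s$ has finite index and acts freely on the Bass–Serre tree $T$. The image $u_E$ of $u$ is a nontrivial element of $\widehat F$.

Take a finite quotient of $F$ in which $u_E$ survives, and let $F_1$ be the preimage of the cyclic subgroup it generates. Since $F_1$ is free, its map to this cyclic group lifts to a homomorphism $\varphi:F_1\to\mathbb Z$, and $\varphi(u_E)\ne0$. Represent $\varphi$ by a cochain on $F_1\backslash T$. Its pullback along the equivariant map $\widetilde M\to T$, which collapses all edges except the $s$-edges, is the required wall cocycle. ∎

In the next lemma, balls in $(\mathbb Z/q)^S$ are taken in the quotient of the $\ell^\infty$ metric.

**Lemma 4.3.** *Let $I$ be a finite set, and let $a\ge2$ and $R\ge0$ be integers. There are a multiple $q$ of $a$ and functions $\sigma_S:(\mathbb Z/q)^S\to\{0,1\}$, for $S\subseteq I$, with the following property.*

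*Let $x,v\in\mathbb Z^I$, suppose $v_i\not\equiv0\pmod a$, and choose $\varepsilon_S\in\{0,1\}$ for each $S\ni i$. Then there is $t\in\mathbb Z$ such that, for every $S\ni i$, the function $\sigma_S$ equals $\varepsilon_S$ on the whole $R$-ball about the projection of $x+tv$.*

*Proof.* Put $d=|I|$ and $q=a^n$. Choose all values of all the functions independently and uniformly at random.

Fix $x,v,i$ and $(\varepsilon_S)$. Some prime divides $a$ to a higher power than it divides $v_i$, so $v_i$ has order at least $2^n$ in $\mathbb Z/q$. We can therefore choose at least $2^n/(4R+1)$ values of $t$ for which the residues $x_i+tv_i$ are pairwise more than $2R$ apart.

For these values of $t$ the relevant balls are disjoint, so the desired events are independent. Each has probability at least $\eta=2^{-2^d(2R+1)^d}$. Only the residues of $x$ and $v$ modulo $q$ matter. So the probability that the lemma fails is at most
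$$a^{2dn}\,d\,2^{2^d}(1-\eta)^{2^n/(4R+1)},$$
which tends to zero as $n\to\infty$. ∎

## 5. The colouring theorem

**Theorem 5.1.** *Let $G\in\mathcal V$, let $N\trianglelefteq G$ have finite index, and let $r\ge1$. There is an $N$-admissible quotient $G'\in\mathcal V$ with a periodic colouring whose $r$-components are finite.*

*Proof.* Let $\Omega$ be the union of the cosets of $N$ that contain no torsion element. If $\Omega$ is empty, take $G'=G/N$. Assume from now on that it is not. The set $\Omega$ is conjugation invariant, and by (V3) the compact set $\overline\Omega$ contains no torsion element. We must keep the image of $\Omega$ free of torsion.

Choose a finite-index normal subgroup $\Gamma=\pi_1M$ of $G$, with $M$ compact and special. Let $X=\widetilde M$, with base vertex $x_0$, and use the path metric on its 1-skeleton. Choose an integer $\delta\ge1$ such that geodesic triangles are $\delta$-slim.

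Fix a $\Gamma$-equivariant map $f:G\to X^{(0)}$. Choose an integer $\rho\ge\dim X$ such that $d(g,g')\le r$ implies $d(f(g),f(g'))\le\rho$. Put
$$L=2\rho+8\delta+1,\qquad \kappa=\rho+3\delta,\qquad R=\kappa+2\delta .$$
These constants do not depend on the covers chosen below.

### Step 1. A finite cover

Let $M_1=\Gamma_1\backslash X$ be a finite cover of $M$, and let $I$ be its set of hyperplanes, each given a co-orientation. The *type* of a hyperplane of $X$ is its image in $I$. Counting signed crossings of each type along paths from $x_0$ gives a map $h:X^{(0)}\to\mathbb Z^I$ and a homomorphism $v:\Gamma_1\to\mathbb Z^I$, with
$$h(\gamma x)=h(x)+v(\gamma).$$

We claim that we can choose $\Gamma_1\trianglelefteq G$ and an integer $q_0\ge2$ so that the following hold, with $m=[G:\Gamma_1]$.

**(A)** If two disjoint hyperplanes of $X$ are crossed by one edge path of length at most $L$, then their types are distinct and do not cross.

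**(B)** $v(g^m)\notin q_0\widehat{\mathbb Z}^I$ for every $g\in\overline\Omega$.

For (A), there are finitely many $\Gamma$-orbits of such pairs $W,W'$. For each pair, the set $\{\gamma\in\Gamma:\gamma W'\cap W\ne\emptyset\}$ is a finite union of double cosets of the quasiconvex stabilisers of $W$ and $W'$. It does not contain $1$. By (V1), every sufficiently small finite-index normal subgroup misses all these sets, and this gives (A).

For (B), each $g\in\overline\Omega$ has a nontrivial power in $\widehat\Gamma$. By Lemma 4.2, some wall cocycle on some finite cover is nonzero on a power of $g$. The same cocycle and exponent work in a neighbourhood of $g$. By compactness, finitely many covers suffice for all of $\overline\Omega$.

Take $M_1$ to cover all of them. A wall cocycle on $M_1$ is an integer combination of the coordinates of $v$. Since $\widehat{\mathbb Z}$ is torsion-free, $v(g^m)\ne0$ for all $g\in\overline\Omega$. These values form a compact set, which therefore misses some $q_0\widehat{\mathbb Z}^I$.

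### Step 2. Selecting hyperplanes

Apply Lemma 4.3 to $I$, with $a=q_0$ and radius $L$, obtaining $q$ and the functions $\sigma_S$. For each two-element set $\{i,j\}$, identify $\{0,1\}$ with $\{i,j\}$, so that $\sigma_{\{i,j\}}$ takes the values $i$ and $j$.

Let $I_i$ consist of $i$ and all types that do not cross $i$. Let $W$ be a hyperplane of $X$ of type $i$. The initial vertices of the positively oriented edges dual to $W$ are connected by edges whose types cross $i$. So the coordinates $h_j$, for $j\in I_i$, are constant on these vertices. Their residues form a vector $y\in(\mathbb Z/q)^{I_i}$. Call $(i,y)$ the *label* of $W$.

Say that a label $(i,y)$ is *selected* if, for every $j\in I_i\setminus\{i\}$, the function $\sigma_{\{i,j\}}$ equals $i$ on the $L$-ball about $(y_i,y_j)$. A hyperplane is selected if its label is.

**(A′)** *Two distinct selected hyperplanes crossed by one edge path of length at most $L$ must cross each other.*

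Indeed, otherwise their types $i,j$ are distinct and do not cross, by (A). The $\{i,j\}$-coordinates of their labels are within distance $L$ of each other. At either of these two points, $\sigma_{\{i,j\}}$ would have to equal both $i$ and $j$.

Let $I'$ be the set of selected labels. The group $\Gamma_2=v^{-1}(q\mathbb Z^I)$ preserves labels. Counting signed crossings with each selected label gives a map $h':X^{(0)}\to\mathbb Z^{I'}$ and a homomorphism $v':\Gamma_2\to\mathbb Z^{I'}$, with
$$h'(\gamma x)=h'(x)+v'(\gamma).$$
The map $h'$ is 1-Lipschitz. Put $q_1=qq_0$.

**(B′)** *$v'(g^{mq})\notin q_1\widehat{\mathbb Z}^{I'}$ for every $g\in\overline\Omega$.*

By continuity it suffices to treat $g\in\Omega$. Put $\gamma=g^m$, and use (B) to choose $i$ with $v_i(\gamma)\not\equiv0\pmod{q_0}$. Let $w$ be the projection of $v(\gamma)$ to $(\mathbb Z/q)^{I_i}$.

Let $c(y)$ be the signed number of crossings with label $(i,y)$ along a path from $x_0$ to $\gamma x_0$. The corresponding number for a path from $x_0$ to $\gamma^qx_0$ is
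$$e(y)=\sum_{t=0}^{q-1}c(y-tw).$$
It follows that $e(y+w)=e(y)$ and $\sum_ye(y)=q\,v_i(\gamma)\not\equiv0\pmod{q_1}$. Choose $y$ with $e(y)\not\equiv0\pmod{q_1}$. By Lemma 4.3, some label $(i,y+tw)$ is selected. The coordinate of $v'(\gamma^q)$ at that label is $e(y)$. This proves (B′).

### Step 3. A colouring with quasiconvex components

Apply Lemma 4.3 again, now to $I'$, with $a=q_1$ and radius $R$. We obtain a multiple $q'$ of $q_1$ and, taking $S=I'$, a function $\tau:(\mathbb Z/q')^{I'}\to\{0,1\}$. Colour the vertices of $X$ by
$$\chi(x)=\tau\bigl(h'(x)\bmod q'\bigr).$$
This colouring is invariant under $\Gamma_3=(v')^{-1}(q'\mathbb Z^{I'})$, a finite-index normal subgroup of $\Gamma_2$.

**Claim.** *Every $\rho$-component $C$ of $\chi$ is $\kappa$-quasiconvex.*

First let $x,y\in C$ with $d(x,y)\le L$. Order the hyperplanes separating $x$ from $y$ by declaring $W<W'$ if $W$ separates $x$ from $W'$. Edge geodesics from $x$ to $y$ correspond to the linear extensions of this partial order.

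By (A′), the selected hyperplanes among these cross pairwise. They therefore form an antichain of size at most $\dim X\le\rho$. Some linear extension lists them consecutively: list first the elements strictly below a member of the antichain, then the antichain, then the rest.

Along the corresponding geodesic, $h'$ is constant before this block of crossings and constant after it. Omitting the vertices interior to the block gives a $\rho$-chain in $C$ from $x$ to $y$ whose total length is exactly $d(x,y)$.

Now let $x,y\in C$ be arbitrary. Choose a $\rho$-chain in $C$ joining them with least total length. Join its consecutive points by geodesics to form a path $\alpha$. Any subpath of length at most $L-2\rho$ lies between two chain points that are at most $L$ apart along $\alpha$. By the short-distance case and minimality, it is geodesic.

Thus $\alpha$ is an $(8\delta+1)$-local geodesic. By [BH, III.H.1.13], every geodesic from $x$ to $y$ lies within $3\delta$ of $\alpha$, and hence within $\kappa$ of $C$. This proves the claim.

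The group $\Gamma_3$ permutes the components and has finitely many orbits of vertices. So there are finitely many orbits of components, and $H_C=\operatorname{Stab}_{\Gamma_3}(C)$ has finitely many orbits on $C$. In particular $H_C$ is quasiconvex in $G$.

### Step 4. No element of $\overline\Omega$ has a positive power in $\overline{H_C}$

Suppose $g\in\overline\Omega$ and $g^j\in\overline{H_C}$ with $j\ge1$. Put $\hat\gamma=g^{mq}\in\widehat{\Gamma_2}$ and $u=\hat\gamma^j$. Then $u$ lies in $\overline{H_C}$, has infinite order, and commutes with $\hat\gamma$.

Choose $\gamma\in\Gamma_2\cap\hat\gamma\,\widehat{\Gamma_3}$. By (B′) and the fact that $q_1\mid q'$, we have $v'(\gamma)\notin q_1\mathbb Z^{I'}$.

For every $t$, the element $u$ lies in $\hat\gamma^t\overline{H_C}\hat\gamma^{-t}$. So it is conjugate in $\widehat{\Gamma_3}$ into the closure of each of the groups
$$\gamma^tH_C\gamma^{-t},\qquad 0\le t<q'.$$
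Apply Lemma 4.1 in the group $\Gamma_3$. We obtain an element $z\in\Gamma_3$ of infinite order and elements $a_t\in\Gamma_3$ such that $z$ preserves every set $a_t\gamma^tC$.

Let $x$ be a vertex on a geodesic line joining the two boundary fixed points of $z$. Then $x$ lies within $R$ of every nonempty $z$-invariant $\kappa$-quasiconvex set. Indeed, if $c$ is a point of such a set, geodesics from $z^{-n}c$ to $z^nc$ subconverge to a line within $\kappa$ of the set, and two lines with the same endpoints are $2\delta$-close.

Hence each vertex $y_t=\gamma^{-t}a_t^{-1}x$ lies within $R$ of $C$. Also
$$h'(y_t)\equiv h'(x)-t\,v'(\gamma)\pmod{q'}.$$
Since $h'$ is 1-Lipschitz, the $R$-ball about every point of this progression contains a point at which $\tau$ takes the colour of $C$. But Lemma 4.3 provides one such ball on which $\tau$ takes only the other colour. This is a contradiction.

### Step 5. Making the components finite

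Let $\mathcal H$ consist of the groups $H_C$, for representatives $C$ of the $\Gamma_3$-orbits of components. Let $J$ be the height of $\mathcal H$ in $G$. By Step 4 and compactness, there is a finite-index $N'\trianglelefteq G$, contained in $N\cap\Gamma_3$, such that
$$g^j\notin HN'\qquad(g\in\Omega,\ H\in\mathcal H,\ 1\le j\le J).\tag{$*$}$$

Suppose $J>0$, and let $P\in\mathcal P(\mathcal H)$. Consider the cosets $aH$, with $H\in\mathcal H$, that are fixed by a finite-index subgroup of $P$. There are between $1$ and $J$ of them, and $P$ permutes them. So every $g\in P$ has a power $g^j$, with $1\le j\le J$, that is conjugate into a member of $\mathcal H$. By $(*)$, we have $P\cap\Omega=\emptyset$.

Apply (V5) with $K_P=\dot P\cap N'$. The quotient lies in $\mathcal V$. By (V5b), the image of $\Omega$ contains no torsion element. By (V5c), the image of $\mathcal H$ consists of quasiconvex subgroups and has smaller height.

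Condition $(*)$ is a statement about the finite group $G/N'$, so it remains true in the quotient, and we can repeat the argument. After at most $J$ fillings we reach $G'\in\mathcal V$ in which every member of $\mathcal H$ has finite image. The kernel of $G\to G'$ lies in $N'$, and the image of $\Omega$ contains no torsion element. So $G\to G'$ is $N$-admissible.

Finally, $\chi\circ f$ is an $N'$-invariant colouring of $G$, so it descends to a periodic colouring of $G'$. Each $r$-component in $G$ lies in some $f^{-1}(C)$, which is a finite union of right cosets of $H_C$. Monochromatic $r$-chains in $G'$ lift to $G$. Hence all $r$-components in $G'$ are finite. ∎

## 6. Consequences of periodic colourings

**Proposition 6.1.** *Let $G$ be finitely generated and residually finite. Suppose that for every $r$ it has a periodic colouring with finite $r$-components. Then:*

1. *$\operatorname{asdim}G\le1$, and $G$ is amenable;*
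2. *$G$ has a characteristic module over $\mathbb Z$ of projective dimension at most 2;*
3. *$\operatorname{hd}_{\mathbb Q}G\le1$ and $\operatorname{cd}_{\mathbb Q}G\le2$.*

*Proof.* (1) By periodicity, the components of each colouring have uniformly bounded diameter. This is the definition of $\operatorname{asdim}G\le1$.

Amenability follows by a standard averaging argument. Take a colouring with finite $2s$-components, invariant under a finite-index subgroup $N$. For each component $C$, let $\mu_C$ be the uniform probability measure on $C$, and put $f_C(x)=\max\{0,s-d(x,C)\}$. At each $x$, at most two of these numbers are nonzero, and their sum is at least $s$. The probability measures
$$\xi_x=\frac{\sum_Cf_C(x)\mu_C}{\sum_Cf_C(x)}$$
satisfy $\xi_{nx}=n\xi_x$ for $n\in N$, and $\|\xi_x-\xi_{xa}\|_1\le8/s$ for each generator $a$.

Let $\mu$ be the average of $x^{-1}\xi_x$ over $N\backslash G$. Then $a\mu$ is the average of $x^{-1}\xi_{xa}$, so $\|a\mu-\mu\|_1\le8/s$. This is Reiter's condition for amenability.

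(2) Let $A$ be the $\mathbb ZG$-module of functions $G\to\mathbb Z$ that factor through a finite quotient. It is the union of a countable chain of modules $\mathbb Z^{G/N}$, each a direct summand of the next as an abelian group. So $A$ is a countable free abelian group. Evaluation at $1$ splits the inclusion of the constant functions over $\mathbb Z$.

We show that $A$ has flat dimension at most 1. Let $C_*$ be the homogeneous bar resolution of $G$. Let $C_*^r$ be the subcomplex spanned by tuples of diameter at most $r$. For any $G$-module $V$,
$$\operatorname{Tor}^{\mathbb ZG}_j(V,A)=H_j\bigl((V\otimes A)\otimes_GC_*\bigr).$$
Every class in this group is represented, for some $r$ and all sufficiently small finite-index normal subgroups $N$, by a cycle in
$$(V\otimes\mathbb Z^{G/N})\otimes_GC_*^r\cong V\otimes_NC_*^r.$$

Choose $N$ to preserve a colouring with finite $r$-components. By residual finiteness and the bound on their diameters, we may assume that $N$ permutes the components freely. Let $Y$ be the graph whose vertices are the components, with two joined when their distance is at most $r$. The group $N$ preserves colours, so it acts freely on $Y$.

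A set of diameter at most $r$ meets at most two components. Sending points to their components therefore gives an $N$-chain map $C_*^r\to C_*(Y)$. Since $C_*(Y)$ is a complex of free modules, there is also an $N$-chain map $C_*(Y)\to C_*$ preserving augmentation. The composite is $N$-chain homotopic to the inclusion $C_*^r\to C_*$.

As $Y$ is one-dimensional, our class vanishes when $j\ge2$. So $\operatorname{fd}_{\mathbb ZG}A\le1$. Countably presented flat modules have projective dimension at most 1 [Je], and hence $\operatorname{pd}_{\mathbb ZG}A\le2$.

(3) Averaging over finite quotients makes $\mathbb Q$ a $\mathbb QG$-direct summand of $A\otimes\mathbb Q$. The bounds on the flat and projective dimensions of $A$ now give the result. ∎

## 7. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Let $G_1\in\mathcal V$ be non-elementary, for example free of rank two, and put $N_1=G_1$. For $k\ge2$ we construct a group $G_k\in\mathcal V$, an $N_{k-1}$-admissible epimorphism $G_{k-1}\to G_k$, and finite-index normal subgroups $N_k\le\Lambda_k$ of $G_k$, such that:

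* **(i)** $N_k$ lies in the image of $N_{k-1}$ and contains no nontrivial element of length at most $k$;
* **(ii)** $N_k\le\Lambda_k$ is a $(k,p)$-witness for every prime $p\le k$;
* **(iii)** if $k\ge3$, then $G_k$ has an $N_k$-invariant colouring with finite $k$-components.

For $k=2$, use Proposition 3.3 and residual finiteness.

For $k\ge3$, first apply Theorem 5.1 to $G_{k-1}$ and $N_{k-1}$, with $r=k$. The resulting group $G'$ has a $(k-1,2)$-witness, by Lemma 3.2. By Lemma 3.1, it does not act with finite stabilisers on a point or a line. So it is non-elementary.

Choose a finite-index normal subgroup of $G'$ that preserves the colouring and lies in the image of $N_{k-1}$. Apply Proposition 3.3 with this subgroup to obtain $G_k$. The colouring descends to $G_k$, and its components remain finite because chains lift. Taking $N_k$ sufficiently small gives (i)–(iii).

Let $G=\varinjlim G_k$. Every torsion element of $G$ is the image of a torsion element at some finite stage. So each map $G_k\to G$ is $N_k$-admissible. By Lemma 3.2, $G$ has a $(k,p)$-witness whenever $k\ge p$. Lemma 3.1 now proves part (2) of the theorem.

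By (i), a word of length at most $k$ is trivial in $G$ if and only if it is trivial in the finite quotient $G_k/N_k$. Hence $G$ is residually finite. The colourings in (iii) descend to $G$, so Proposition 6.1 applies.

Let $A$ be the characteristic module it provides. For any commutative ring $R$, the module $A\otimes R$ is characteristic over $R$ and has projective dimension at most 2. By [St, §2],
$$\operatorname{Gcd}_RG\le\widetilde{\operatorname{Gcd}}_RG\le2,\qquad \operatorname{silp}\mathbb ZG=\operatorname{spli}\mathbb ZG\le3 .$$

By part (2), $G$ does not act on a tree with finite stabilisers. Hence $\operatorname{Gcd}_{\mathbb Z}G\ge2$ by [BDT], and $\operatorname{cd}_{\mathbb Q}G\ge2$ by [Du]. Finally, $G$ is infinite and finitely generated, so neither $\operatorname{asdim}G$ nor $\operatorname{hd}_{\mathbb Q}G$ is zero. ∎

*Proof of Corollary C.* (1) Finite $\mathfrak F$-cohomological dimension would give a finite-length resolution of $\mathbb Z$ by direct summands of permutation modules with finite stabilisers [Nu]. Reduce it modulo 2 and restrict to the image of $\Lambda_k$. For large $k$ this contradicts Lemma 3.1.

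(2) Suppose $G=\varinjlim G_\alpha$ with $\operatorname{cd}_{\mathbb Q}G_\alpha\le1$. Take a $(2,2)$-witness $N\le\Lambda$ in $G$, and let $\Lambda_\alpha$ be the preimage of $\Lambda$ in $G_\alpha$. Homology commutes with filtered colimits, so some map $\Lambda_\alpha\to\Lambda/N$ is nonzero on $H_2(-;\mathbb F_2)$, and hence on $H^2(-;\mathbb F_2)$. This map kills torsion. But $\Lambda_\alpha$ acts on a tree with finite stabilisers [Du], contradicting Lemma 3.1.

(3) A countable elementary amenable group of finite rational cohomological dimension has finite Hirsch length [Hil]. It therefore has a finite-dimensional $\underline EG$ [FN]. ∎

## 8. A finitely presented counterexample

*Proof of Theorem B.* We first show that the two-generator group $G$ can be chosen with solvable word problem.

A stage of the construction in Section 7 is specified by finite data: a finite presentation, an epimorphism to a finite group, and a subgroup and a colouring of that finite group. If such data form a valid next stage, this can be verified in finite time, as follows.

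* Hyperbolicity can be verified, with a hyperbolicity constant, by [Pa]. The constant gives a solution to the word problem and a finite list representing all conjugacy classes of torsion elements. This decides admissibility, condition (i), and the torsion condition in (ii).
* Virtual compact specialness is verified by enumerating finite-index subgroups, compact special cube complexes and isomorphisms of finitely presented groups.
* The cohomological condition in (ii) is verified by finding, for each $p\le k$, a mod $p$ bar cycle of $\Lambda_k$ with nonzero image in $H_k(\Lambda_k/N_k;\mathbb F_p)$.
* Condition (iii) is verified by listing the components of finitely many coset representatives.

Section 7 shows that every valid stage can be extended. An exhaustive search therefore produces a computable sequence of stages. The finite quotients $G_k/N_k$ then solve the word problem in $G$.

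We now use Higman's rope trick [Hig]. Write $G=F/U$ with $F$ free of rank two, and form the double $D=F*_UF$. A Schreier basis of $U$ is computable. Identifying the two copies of each basis element gives a recursive aspherical presentation of $D$ on four generators. Sapir [Sa] proved that every finitely generated group with such a presentation embeds in a group with a finite aspherical presentation. So $D$ embeds in a finitely presented group $K$ with $\operatorname{cd}K\le2$.

Let $\varphi:D\to G$ be the quotient map on the first copy of $F$ and the trivial map on the second. Form the HNN extension
$$G^+=\bigl\langle K\times G,\ s\ \bigm|\ s^{-1}(d,1)s=(d,\varphi(d)),\ d\in D\bigr\rangle .$$

This group is finitely presented. To see this, keep the relations of $K$, the relations saying that the generators of $K$ and $G$ commute, and the displayed relations for the four generators of $D$. For $w\in U$, the two copies $w_1,w_2$ of $w$ are equal in $K$. The retained relations give
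$$s^{-1}w_1s=w_1w_G,\qquad s^{-1}w_2s=w_2,$$
where $w_G$ is the word $w$ in the generators of $G$. So they imply $w_G=1$.

The group $G^+$ contains $G$, so it satisfies part (2) of Theorem A.

Regard $A$ as a $(K\times G)$-module on which $K$ acts trivially. Tensoring resolutions shows that it is a characteristic module of projective dimension at most 4. So $\widetilde{\operatorname{Gcd}}_{\mathbb Z}(K\times G)\le4$. The Bass–Serre tree gives an exact sequence
$$0\to\mathbb Z[G^+/D]\to\mathbb Z[G^+/(K\times G)]\to\mathbb Z\to0 .$$
The first term has projective dimension at most 2. The second has projectively coresolved Gorenstein flat dimension at most 4, since induction does not increase that dimension [St, §1]. Hence
$$\operatorname{Gcd}_{\mathbb Z}G^+\le\widetilde{\operatorname{Gcd}}_{\mathbb Z}G^+\le4 .\qquad\blacksquare$$
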